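\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\mathbf{k}}

\title[Abundance for foliations of rank one]{Abundance for foliations of rank one and the Painlev\'e equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
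We solve the abundance problem for rank one foliations of positive Kodaira dimension on threefolds: abundance fails exactly for the Painlev\'e equations and the inhomogeneous Picard equations, up to base change. In any dimension $n$, we show that there are no other counterexamples of Kodaira dimension at least $n-2$. The main step is a birational classification of the second order algebraic differential equations that are not of general type.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The abundance conjecture predicts that the Kodaira dimension $\kappa$ of a projective variety with mild singularities equals its numerical dimension $\nu$. Both invariants make sense for a foliation $\cF$ with canonical singularities, and $\cF$ is called \emph{abundant} if $\kappa(\cF)=\nu(\cF)$. Not every foliation is abundant, so the abundance problem for foliations is to find the exceptions.

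On surfaces the problem was solved by McQuillan and Brunella \cite{McQ08,Bru15}. The exceptions are the Hilbert modular foliations, which have $\kappa=-\infty$ and $\nu=1$. In particular, a foliated surface with $\kappa\geq0$ is abundant. For rank one foliations on threefolds, models with canonical singularities exist by McQuillan and Panazzolo \cite{MP13}. Minimal models exist by work of McQuillan and of Cascini and Spicer \cite{CS20}, which Li extended to generalized foliated quadruples \cite{Li25}. Cascini and Spicer have also proved abundance when $K_\cF\equiv0$, and abundance is automatic when $K_\cF$ is big. To our knowledge, the exceptions in the intermediate cases have not been classified. We refer to \cite{CS26} for a survey of the subject.

\subsection{Main results}
Suppose that $\cF$ is generated by a derivation $\partial$ of $\C(X)$ which preserves the subfield $\C(Y)$ given by a rational fibration $X\dashrightarrow Y$ in surfaces. Then $\cF$ is a second order differential equation with coefficients in $\C(Y)$. We say that $\cF$ is of \emph{Painlev\'e type} over $Y$ if, over the algebraic closure of $\C(Y)$, this equation is birationally equivalent to one of $P_{\rm I},\dots,P_{\rm VI}$. We say that it is of \emph{Picard type} if it is equivalent to an equation
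\begin{equation}\label{eq:picard}
\Big(s(1-s)\frac{d^2}{ds^2}+(1-2s)\frac{d}{ds}-\frac14\Big)\int_\infty^{q}\frac{dx}{\sqrt{x(x-1)(x-s)}}=c
\end{equation}
for the unknown $q$, where $s$ and $c$ lie in the field of coefficients. See Definition~\ref{def:types} for the precise meaning. Our first result is the following.

\begin{theorem}\label{thm:threefold}
Let $\cF$ be a rank one foliation with canonical singularities on a normal complex projective threefold $X$, and assume that $\kappa(\cF)\geq1$. Then $\cF$ is not abundant if and only if it is of Painlev\'e type or of Picard type over a curve. In that case $\kappa(\cF)=1$ and $\nu(\cF)=2$.
\end{theorem}

Every Painlev\'e equation, with any values of its parameters, gives such examples (Example~\ref{ex:exist}). So these equations, which were found by asking that solutions have no movable branch points, are also singled out by a numerical condition. The classification extends to every dimension.

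\begin{theorem}\label{thm:main}
Let $\cF$ be a rank one foliation with canonical singularities on a normal complex projective variety $X$ of dimension $n\geq3$. Assume that $\kappa(\cF)\geq n-2$ and that $\cF$ is not abundant. Then $\kappa(\cF)=n-2$, $\nu(\cF)=n-1$, and $\cF$ is of Painlev\'e type or of Picard type over the base of its Iitaka fibration. In particular, $X$ is uniruled.
\end{theorem}

We do not treat threefolds with $\kappa(\cF)\leq0$. Further exceptions occur there; see Example~\ref{ex:theta}.

Both theorems come from a classification over a differential field $(\kk,\delta)$. The polar divisor $\Pi$ below is the canonical divisor of the equation; see Definition~\ref{def:polar}.

\begin{theorem}\label{thm:surface}
Let $S$ be a smooth projective surface over $\kk$, and let $\partial$ be a derivation of $\kk(S)$ extending $\delta$. Assume that its polar divisor $\Pi$ has simple normal crossing support and is not big.
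\begin{enumerate}
\item If $\nu(\Pi)=0$, then $\partial$ is regular on a smooth projective model of $S$.
\item If $\kappa(\Pi)=1$, then $\partial$ preserves a subfield of transcendence degree one over $\kk$.
\item If $\kappa(\Pi)=0$ and $\nu(\Pi)=1$, then $(S,\partial)$ is of Painlev\'e type or of Picard type.
\end{enumerate}
\end{theorem}

The closest earlier work is that of Okamoto \cite{Oka79}, Sakai \cite{Sak01}, and Saito, Takebe and Terajima \cite{STT02}. They relate the Painlev\'e equations to rational surfaces with a nef anticanonical divisor which does not move. The content of (3) is that such a surface, or its elliptic ruled analogue, must appear. Derivations as in (1) were studied by Buium \cite{Bui86}.

\subsection{Idea of the proof}
We restrict to the generic fibre $S$ of the Iitaka fibration, where $K_\cF$ is represented by $\Pi$. Let $P$ be the positive part of $\Pi$. If $P$ has a non-invariant component, then the time needed to reach this component is a formal function along $P$, and its negative powers force $P$ to move. The difficulty is to control this function near the other components. We do so in Section~\ref{sec:noninv}, by comparing the poles of the iterates $\partial^k$.

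If all components of $P$ are invariant, then each carries a twisted vector field, and adjunction gives $K_S\cdot P\leq0$. As $P$ does not move, it is then proportional to $-K_S$ on a suitable model. There $\partial$ is identified by its action on de Rham cohomology.

The division into transverse and invariant poles is borrowed from the study of meromorphic vector fields on surfaces, by McQuillan and Brunella \cite{McQ08,Bru15} and by Guillot and Rebelo \cite{GR12}. Their results do not apply here, because $\partial$ is not $\kk$-linear.

\section{Preliminaries}

Throughout, $\kk$ is a field abstractly isomorphic to $\C$, such as the algebraic closure of the function field of a complex variety, and $\delta$ is a derivation of $\kk$. Algebraic results on complex surfaces therefore hold over $\kk$. We follow the terminology of \cite{KM98}. On normal surfaces we use Mumford's pullback. Negative definite curves are contracted in the category of algebraic spaces \cite{Art70}.

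\subsection{Basic definitions}
A rank one foliation $\cF$ on a normal variety $X$ is a saturated subsheaf $\cO_X(-K_\cF)\subset T_X$. It has \emph{canonical singularities} if $K_\cF$ is $\Q$-Cartier and $K_{\cF'}-\mu^*K_\cF\geq0$ for every projective birational morphism $\mu\colon X'\to X$, where $\cF'$ is the induced foliation. For a divisor $D$ we write $\nu(D)$ for Nakayama's $\kappa_\sigma(D)$. We put $\kappa(\cF)=\kappa(K_\cF)$ and $\nu(\cF)=\nu(K_\cF)$. These can be computed on any $X'$ as above.

We use three properties of $\nu$ from \cite[Chapter V]{Nak04}. It does not decrease when an effective divisor is added. For nef divisors it is the usual numerical dimension. For a fibration $X\to Y$ of smooth projective varieties with geometric generic fibre $S$, we have
\begin{equation}\label{eq:easy}
\nu(D)\leq\dim Y+\nu(D|_S).
\end{equation}

\subsection{Differential surfaces}

\begin{definition}\label{def:polar}
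A \emph{differential surface} $(S,\partial)$ is a normal proper surface $S$ over $\kk$ together with a derivation $\partial$ of $\kk(S)$ extending $\delta$. For a prime divisor $C$ with uniformizer $z\in\cO_{S,C}$, let $e_C$ be the least $e\geq0$ such that $z^e\partial$ preserves $\cO_{S,C}$. The \emph{polar divisor} is $\Pi=\sum e_CC$. By normality, $\partial$ preserves $\cO_S$ outside $\Supp\Pi$, and we say that it is \emph{regular} there.

A component $C$ of $\Pi$ is \emph{invariant} if $\ord_C(\partial z)>-e_C$. We put $m_C=e_C$ if $C$ is invariant, and $m_C=e_C+1$ otherwise.
\end{definition}

These notions depend only on the valuation $\ord_C$. Writing a function $\varphi$ as a unit times a power of $z$, we get
\begin{equation}\label{eq:order}
\ord_C(\partial\varphi)\geq\ord_C(\varphi)-m_C .
\end{equation}
Suppose that $S$ and $C$ are smooth and that $C$ is not invariant. The leading term of $\partial z/z$ is then a non-zero rational section $\psi_C$ of $\cO_C(m_CC)$. It does not depend on $z$, and it is regular away from the other components of $\Pi$. If $\ord_C\varphi=j\neq0$, then equality holds in \eqref{eq:order}, and the leading term of $\partial\varphi$ is $j\psi_C$ times that of $\varphi$.

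\begin{lemma}\label{lem:adj}
Let $S$ be smooth, and let $D$ be a reduced simple normal crossing divisor consisting of invariant components of $\Pi$. For each component $C$ of $D$, the derivation $\partial$ induces a non-zero section of $T_C\otimes\cO_C(\Pi)$ which vanishes on $C\cap(D-C)$. In particular,
\[
\Pi\cdot C\geq(K_S+D)\cdot C.
\]
\end{lemma}

\begin{proof}
Let $\pi$ be a local equation of $\Pi$, and put $v=\pi\partial$. Then $v$ preserves $\cO_S$ and the ideal of each component of $D$, and it maps $\kk$ into the ideal of $C$. Hence it induces a $\kk$-linear derivation of $\cO_C$ which vanishes on $C\cap(D-C)$. This derivation is non-zero by the minimality of $e_C$.
\end{proof}

\begin{lemma}\label{lem:lift}
If $\partial$ is regular near a point of a normal surface, then it is regular over that point on the minimal resolution.
\end{lemma}

\begin{proof}
The derivation preserves the maximal ideal of a singular point. Otherwise, by Zariski's lemma \cite[Theorem 30.1]{Mat86}, the complete local ring would be a power series ring over a normal ring of dimension one, hence regular. A regular derivation remains regular after blowing up an ideal that it preserves, and after normalization \cite{Sei66}. Finitely many normalized blow-ups of singular points give a resolution, and this resolution dominates the minimal one.
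\end{proof}

\subsection{Nef divisors of square zero}

\begin{lemma}\label{lem:minimal}
Let $P\not\equiv0$ be a nef $\Q$-divisor on a smooth projective surface $S$, with $P^2=K_S\cdot P=0$. Contract $(-1)$-curves on which $P$ is trivial until none is left. Let $S_1$ be the resulting surface, and let $P_1$ be the image of $P$. Then $K_{S_1}+tP_1$ is nef for $t\gg0$, and $K_{S_1}\equiv cP_1$ for some $c\in\Q$.
\end{lemma}

\begin{proof}
Each $K_{S_1}$-negative extremal ray contains a curve $C$ with $-K_{S_1}\cdot C\leq3$. Suppose that $P_1\cdot C=0$. Then $C$ is not a $(-1)$-curve, so $C^2\geq0$. By the Hodge index theorem $C$ is proportional to $P_1$, contradicting $K_{S_1}\cdot P_1=0$. Thus $P_1\cdot C>0$, and these numbers have bounded denominators. The first claim follows from the cone theorem. The second holds because a nef class orthogonal to $P_1$ is proportional to $P_1$.
\end{proof}

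\subsection{Painlev\'e and Picard types}\label{sub:types}
Let $S$ be a smooth rational surface with $-K_S$ nef, $K_S^2=0$ and $h^0(-K_S)=1$. Let $D\in|-K_S|$, put $U=S\setminus D$, and let $\omega$ be a $2$-form with divisor $-D$. Then $D$ has the type of a non-multiple Kodaira fibre \cite{Sak01}. Let $D^\perp\subset\Pic S$ be the lattice orthogonal to its components.

We call $D$ \emph{additive} if it is not of type $I_r$ for any $r\geq0$. In that case its support is simply connected, and its components are independent in $\Pic S$. Hence
\begin{equation}\label{eq:derham}
H^1_{\rm dR}(U)=0,\qquad H^2_{\rm dR}(U)=\Hom(D^\perp,\kk),
\end{equation}
and the second group is spanned by divisor classes. The class $\chi=[\omega]$ is the \emph{period map}. We use the following results.

\begin{theorem}[\cite{Oka79,Sak01,STT02}]\label{thm:sakai}
Assume that $D$ is additive. Then $\chi(D)\neq0$; normalize $\omega$ so that $\chi(D)=1$. For each type of $D$ there is a smooth projective family of pairs $(\mathcal S,\mathcal D)\to A\times T$, defined over $\Q$, with the following properties. Here $A$ is the affine space of normalized period maps.
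\begin{enumerate}
\item For a suitable marking of $\Pic S$, the pair $(S,D)$ is isomorphic to the fibre over $(\chi,s)$ for some $s\in T$. Regular functions on the fibres of $\mathcal S\setminus\mathcal D$ are constant.
\item For the types $II$, $III$ and $IV$, the space $T$ is a point.
\item For the remaining types $I_0^*,\dots,I_4^*,IV^*,III^*,II^*$, the space $T$ is open in the affine line. The Hamiltonian systems
\[
P_{\rm VI},\ P_{\rm V},\ P_{\rm III}^{D_6},\ P_{\rm III}^{D_7},\ P_{\rm III}^{D_8},\ P_{\rm IV},\ P_{\rm II},\ P_{\rm I},
\]
respectively, with parameters in $A$, define a regular lift of $\partial/\partial s$ to $\mathcal S\setminus\mathcal D$. For each $a\in A$, the family over $\{a\}\times T$ is not isotrivial.
\end{enumerate}
\end{theorem}

Now let $E$ be an elliptic curve over $\kk$, and let $V$ be the non-split extension of $\cO_E$ by itself. The surface $\PP(V)$ is an equivariant compactification of the universal vector extension $E^\natural$ of $E$, and the boundary is the unique section of square zero. Regular functions on $E^\natural$ are constant, so regular vector fields on it are translation invariant. The Gauss--Manin connection gives a regular derivation $\partial_{\rm GM}$ of $E^\natural$ extending $\delta$ \cite{MM74}.

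\begin{definition}\label{def:types}
A differential surface $(S,\partial)$ is of \emph{Painlev\'e type} if $\kk(S)=\kk(q,p)$ and
\[
\partial q=(\delta s)\,H_p(q,p,s;a),\qquad \partial p=-(\delta s)\,H_q(q,p,s;a).
\]
Here $H$ is one of the Hamiltonians of Theorem~\ref{thm:sakai}(3), and $(a,s)\in(A\times T)(\kk)$ satisfies $\delta a=0$ and $\delta s\neq0$.

It is of \emph{Picard type} if it is birational to $(E^\natural,\partial_{\rm GM}+\xi)$, where $\delta j(E)\neq0$ and $\xi$ is an invariant vector field.

A foliation as in the introduction has one of these types over $Y$ if the geometric generic fibre of $X\dashrightarrow Y$ does.
\end{definition}

For $E$ in Legendre form, the Picard type is equation \eqref{eq:picard}; compare \cite{Man98}. We use only the description in Definition~\ref{def:types}.

\section{Non-invariant poles}\label{sec:noninv}

In this section $(S,\partial)$ is as in Theorem~\ref{thm:surface}, and $\Pi=P+N$ is the Zariski decomposition. Thus $0\leq P\leq\Pi$ and $P^2=0$. Since $P\cdot\Pi=0$, the divisor $P$ is trivial on every component of $\Pi$. Consequently, each connected component of $\Supp P$ is a connected component of $\Supp\Pi$.

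\begin{proposition}\label{prop:noninv}
If some component of $P$ is not invariant, then $\kappa(P)=1$.
\end{proposition}

\begin{proof}
Let $C$ be such a component, and let $D$ be the connected component of $\Supp P$ containing it. Let $Q=\sum q_EE$ be the part of $P$ supported on $D$, rescaled so that $q_C=m_C$. Then $Q\cdot E=0$ for every component $E$ of $D$. By Zariski's lemma, every proper subcurve of $D$ is negative definite.

\medskip
\textit{Step 1.} In this step we show that the $\Q$-divisor
\[
\Theta_C:=\Div(\psi_C)+(Q-m_CC)|_C
\]
on $C$ is zero, and that $q_E\leq m_E$ for every $E\subset D$.

Let $\Gamma$ be a connected component of $D-C$. Contract it, let $R$ be the henselian local ring of the resulting normal point, and let $S_R\to\Spec R$ be the resolution induced by $S$. Choose $g\in R$ of order exactly one along each branch of $C$. On $\Spec R$ the derivation $\partial$ has poles only along these branches, and hence so does $\partial^kg$. As $m_C\geq2$, the integers $1-km_C$ are all non-zero. So $\partial^kg$ has order $1-km_C$ along each branch, and its leading term is a non-zero constant times $\psi_C^k$ times that of $g$.

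Consider the divisor
\[
A_k=\Div(\partial^kg)+kQ
\]
on $S_R$. It is effective away from $\Gamma$ and has degree zero on each component of $\Gamma$. By the negativity lemma, $A_k\geq0$. Its coefficient along $C$ is one, and at the points of $C\cap\Gamma$ we have
\begin{equation}\label{eq:restrict}
0\leq(A_k-C)|_C=(A_0-C)|_C+k\Theta_C .
\end{equation}
Letting $k\to\infty$, we see that $\Theta_C\geq0$ at these points. This holds for every $\Gamma$, and $\psi_C$ is regular at all other points of $C$. Since $\deg\Theta_C=Q\cdot C=0$, we get $\Theta_C=0$.

Now \eqref{eq:restrict} bounds, independently of $k$, the coefficient of $A_k$ along a component of $\Gamma$ which meets $C$. If the coefficient along $E\subset\Gamma$ is bounded, then $A_k\cdot E=0$ and $A_k\geq0$ bound the coefficients along the neighbours of $E$. As $\Gamma$ is connected, we obtain
\[
\ord_E(\partial^kg)=-kq_E+O(1)\qquad\text{for all }E\subset\Gamma.
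\]
By \eqref{eq:order}, it follows that $q_E\leq m_E$.

If $E$ is not invariant, we may exchange the roles of $C$ and $E$. This replaces $Q$ by $(m_E/q_E)Q$ and gives $m_E\leq q_E$. Hence $q_E=m_E$ and $\Theta_E=0$ for every non-invariant $E\subset D$.

\medskip
\textit{Step 2.} Let $\Delta$ be the sum of the non-invariant components of $D$. Let $\mu\colon S\to S_0$ be the contraction of $D-\Delta$, and put $\Delta_0=\mu_*\Delta$. In this step we show that $S_0$ has quotient singularities.

By Step 1, the divisor $G=\sum_{E\subset D}m_EE-Q$ is effective and $\mu$-exceptional. For an exceptional curve $E$, Lemma~\ref{lem:adj} applied to $D-\Delta$ gives
\[
G\cdot E=(\Pi+\Delta)\cdot E\geq(K_S+D)\cdot E.
\]
Write $K_S+D=\mu^*(K_{S_0}+\Delta_0)+B$, with $B$ exceptional. Then $(B-G)\cdot E\leq0$ for every exceptional $E$, so $B\geq G\geq0$. The numerical log discrepancies of $S_0$ are the coefficients of $B+(\mu^*\Delta_0-\Delta)$. They are positive, because each connected component of $D-\Delta$ meets $\Delta$. Thus $S_0$ is numerically klt, and so it has quotient singularities \cite[\S4.1]{KM98}.

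\medskip
\textit{Step 3.} In this step we solve $\partial\tau=1$ formally along $\Delta_0$. Put $Q_0=\mu_*Q=\sum_{E\subset\Delta}m_E\,\mu_*E$, so that $\mu^*Q_0=Q$.

Near a point of $\Delta_0$, pass to a smooth Galois cover of an \'etale neighbourhood which is \'etale in codimension one. The derivation $\partial$ lifts with the same pole orders. On the cover, let $u$ be an equation of $Q_0$, and let $I$ be the ideal of $\Delta_0$. Since $m_E=e_E+1$ for $E\subset\Delta$, the derivation $\theta=u\partial$ maps $\cO$ into $I$.

The function $\lambda=\partial u$ is regular by \eqref{eq:order}. Its restriction to a branch over $E$ is $m_Eu\psi_E$. The norm of $u$ is a unit times $u^r$, where $r$ is the degree of the cover, and its divisor on $S$ is locally $rQ$. So $\Theta_E=0$ says that $u\psi_E$ has no zero. Therefore $\lambda$ is a unit.

For $\tau=uh$, the equation becomes $(\lambda+\theta)h=1$. The operator $\lambda+\theta$ preserves $I^j$ and acts $\cO$-linearly on $I^j/I^{j+1}\cong\cO/I$. On a branch over $E$ it acts as multiplication by $\lambda(1+j/m_E)$. It is therefore bijective on $I^j/I^{j+1}$ for each $j\geq0$. Hence there is a unique solution $\tau$ divisible by $u$ in the $I$-adic completion, and $\tau/u$ is a unit.

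\medskip
\textit{Step 4.} By uniqueness, the local solutions are Galois invariant and agree on overlaps. For each $i\geq1$, the principal parts of $\tau^{-1},\dots,\tau^{-i}$ are thus linearly independent global sections of $\cO_{S_0}(iQ_0)/\cO_{S_0}$. It follows that
\[
h^0(S_0,iQ_0)\geq i-h^1(S_0,\cO_{S_0}).
\]
Hence $\kappa(P)\geq\kappa(Q)\geq1$. Equality holds since $P^2=0$.
\end{proof}

\section{Classification of differential surfaces}

\subsection{Proof of Theorem~\ref{thm:surface}}
We keep the notation $\Pi=P+N$.

\begin{proof}[Proof of Theorem~{\upshape\ref{thm:surface}}]
If $\nu(\Pi)=0$, then $\Pi=N$ is negative definite. The derivation is regular on the contraction of $\Pi$, and Lemma~\ref{lem:lift} gives (1).

If $\kappa(\Pi)=1$, then $P$ defines a fibration $S\to Z$ over a curve, and $\Pi$ is vertical. For $\varphi\in\kk(Z)$, the function $\partial\varphi$ has no pole on a general fibre, so it lies in $\kk(Z)$. This gives (2).

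From now on we assume that $P\neq0$ and $\kappa(P)=0$.

\medskip
\textit{Step 1.} In this step we determine the surface. By Proposition~\ref{prop:noninv}, every component of $P$ is invariant. We apply Lemma~\ref{lem:adj} to $P_{\rm red}$ and sum the inequalities with the coefficients of $P$. This gives
\[
0=\Pi\cdot P\geq(K_S+P_{\rm red})\cdot P=K_S\cdot P.
\]
If the inequality were strict, then Riemann--Roch would give $\kappa(P)\geq1$. So $K_S\cdot P=0$.

Replace $S$ by the surface of Lemma~\ref{lem:minimal}, and $P$ and $\Pi$ by their images. The supports may no longer have normal crossings. However, $P$ is still nef with $\kappa(P)=0$, we have $0\neq P\leq\Pi$ and $P\cdot\Pi=0$, and the components of $P$ are invariant. Moreover, $K_S\equiv cP$.

Suppose that $c\geq0$. For small rational $\epsilon>0$, the divisor $K_S+\epsilon P\equiv(c+\epsilon)P$ is semi-ample, by log abundance for surfaces. Then $P$ is a non-zero nef effective divisor contained in fibres of a fibration, so $\kappa(P)=1$. This is a contradiction, and hence $c<0$.

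Thus $-K_S$ is nef and not numerically trivial, and $K_S^2=0$. So $S$ is either a $\PP^1$-bundle over an elliptic curve or a rational surface.

\medskip
\textit{Step 2.} Assume that $S=\PP(V)$ over an elliptic curve $E$. As $-K_S$ is nef, $V$ is semistable. We use Atiyah's classification, up to twisting by a line bundle.

If $\deg V$ is odd, or if $V=\cO\oplus L$ with $L$ torsion, then $S$ has an elliptic fibration whose fibres are proportional to $-K_S$. This contradicts $\kappa(P)=0$.

If $V=\cO\oplus L$ with $L$ non-torsion of degree zero, then the only curves on which $K_S$ is trivial are two disjoint sections, with normal bundles $L^{\pm1}$. One of them, say $C$, is a component of $P$. Lemma~\ref{lem:adj} gives a non-zero section of $L^{\pm e_C}$, which is impossible.

So $V$ is the non-split extension of $\cO$ by itself. Since $E^\natural$ contains no complete curve, $\Pi$ is supported on the boundary. Thus $\partial-\partial_{\rm GM}$ is a regular vector field on $E^\natural$, and it is invariant.

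Suppose that $\delta j(E)=0$. Then $S$ is defined over the constants of $\delta$, so it carries a regular derivation extending $\delta$. This differs from $\partial$ by an invariant vector field, which is regular on $S$. Hence $\Pi=0$, a contradiction. Therefore $(S,\partial)$ is of Picard type.

\medskip
\textit{Step 3.} From now on $S$ is rational. By Riemann--Roch there is a divisor $D\in|-K_S|$. Since $\kappa(P)=0$, it is unique and it is a multiple of $P$. We use the notation of \S\ref{sub:types}, and we note that $\cO(U)=\kk$.

A component of $\Pi$ which is not in $D$ is disjoint from $D$. Such components form a negative definite configuration of $(-2)$-curves, because no effective divisor disjoint from $D$ is a positive multiple of $D$ in $\Pic(S)_\Q$. We contract them and apply Lemma~\ref{lem:lift} to see that there are none.

So $\partial$ is regular on $U$. Its Lie derivative acts on $\Omega^\bullet_{U/\kk}$, and
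\begin{equation}\label{eq:lie}
L_\partial\omega=b\,\omega\qquad\text{for some }b\in\cO(U)=\kk.
\end{equation}

\medskip
\textit{Step 4.} In this step we show that $D$ is additive. Suppose that it is of type $I_r$. Then $\Pi=eD$ for some $e\geq1$. This is clear if $r\leq1$. If $r\geq2$, it holds because $\Pi\cdot C\geq0$ for every $C\subset D$, by Lemma~\ref{lem:adj}.

We claim that $\cO_D(eD)$ is trivial. For $r=0$ this follows from Lemma~\ref{lem:adj}. Let $r\geq1$. The proof of that lemma gives, on the normalization of each component, a non-zero vector field with values in $\cO(eD)$ which vanishes at the two points over the nodes. By degree, these zeros are simple and there are no others.

At a node, choose formal coordinates with $D=\{xy=0\}$, and put $v=(xy)^e\partial$. This derivation preserves both branches, so
\[
v(x)=x(\alpha+\cdots),\qquad v(y)=y(\beta+\cdots),\qquad\alpha,\beta\in\kk^*.
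\]
Write $\omega=h\,\frac{dx}{x}\wedge\frac{dy}{y}$, with $h$ a unit. Then
\[
(xy)^e\,\frac{L_\partial\omega}{\omega}
=\frac{v(h)}{h}+\Big(x\frac{\partial}{\partial x}-e\Big)\frac{v(x)}{x}+\Big(y\frac{\partial}{\partial y}-e\Big)\frac{v(y)}{y}.
\]
At the node the right side equals $-e(\alpha+\beta)$, and the left side vanishes by \eqref{eq:lie}. So $\alpha=-\beta$. This is the condition for our vector fields to glue to a nowhere vanishing section of $\omega_D^{-1}(eD)\cong\cO_D(eD)$, and the claim follows.

Since $H^2(S,(e-1)D)=0$, the group $H^1(S,eD)$ surjects onto $H^1(D,\cO_D)\neq0$. Riemann--Roch then gives $h^0(S,eD)\geq2$, a contradiction.

\medskip
\textit{Step 5.} Finally, we identify $\partial$. As $\partial$ is a regular lift of $\delta$ to $U$, the operator $L_\partial$ induces the Gauss--Manin connection on $H^2_{\rm dR}(U)$. Divisor classes are horizontal, so under \eqref{eq:derham} this connection is the action of $\delta$ on values. Normalize $\omega$ so that $\chi(D)=1$. Then \eqref{eq:lie} reads $\delta\chi=b\chi$. Evaluating at $D$ gives $b=0$, so $\delta\chi=0$.

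By Theorem~\ref{thm:sakai}, the pair $(S,D)$ is the fibre over some point $(\chi,s)$. If $T$ is a point, or if $\delta s=0$, then $S$ is defined over the constants. In this case let $\partial'$ be the resulting derivation, which is regular on all of $S$. Otherwise let $\partial'$ be the derivation of Painlev\'e type attached to $(\chi,s)$, which is regular on $U$.

In both cases $\xi=\partial-\partial'$ is a regular vector field on $U$. We have $d(\iota_\xi\omega)=b'\omega$ with $b'\in\kk$, and $b'=0$ because $[\omega]\neq0$. By \eqref{eq:derham}, the closed form $\iota_\xi\omega$ is the differential of a regular function on $U$, so it vanishes. Hence $\partial=\partial'$. Since $\Pi\neq0$, the first case does not occur, and $(S,\partial)$ is of Painlev\'e type.
\end{proof}

\subsection{Non-existence of regular models}
The converse direction of Theorem~\ref{thm:threefold} needs the following fact. It can be deduced from the irreducibility theory of the Painlev\'e equations, due to Nishioka, Umemura and others. We give a direct proof.

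\begin{proposition}\label{prop:noregular}
A derivation of Painlev\'e type or of Picard type has a non-zero polar divisor on every normal projective model.
\end{proposition}

\begin{proof}
Otherwise, by Lemma~\ref{lem:lift}, it is regular on a smooth projective model $S'$.

In the Picard case there is a fibration $S'\to E$. If $\varphi$ is regular on an open subset of $E$, then $\partial\varphi$ is regular on its preimage, and so it comes from $E$. Thus $\delta$ lifts to a regular derivation of $E$. The Kodaira--Spencer class of $E$ vanishes, contradicting $\delta j(E)\neq0$.

In the Painlev\'e case let $(S,D)$ be the fibre given by Theorem~\ref{thm:sakai}, and put $U=S\setminus D$. Suppose that a curve $C\subset U$, with uniformizer $z$, is contracted to a point $x\in S'$.

We claim that $\partial$ preserves the maximal ideal of $\cO_{S,C}$. If not, then $\partial z$ is a unit, and the Taylor homomorphism
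\[
\cO_{S,C}\to\kk(C)[[t]],\qquad\varphi\mapsto\sum_{k\geq0}(\partial^k\varphi)|_C\,\frac{t^k}{k!},
\]
is injective. It sends $\cO_{S',x}$ into $\kk[[t]]$, so it sends $\kk(S)$ into $\kk((t))$. Taking constant terms gives $\kk(C)=\kk$, which is absurd.

By the claim, $\partial$ preserves the maximal ideal of $x$, so it remains regular after blowing up $x$. After finitely many such blow-ups, we may assume that $U\dashrightarrow S'$ contracts no curve.

Let $\alpha\colon W\to S$ and $\beta\colon W\to S'$ be a common resolution, and put $P'=\beta_*\alpha^*D$. A function with poles only on $P'$ is regular on $U$, so it is constant. Hence the nef divisor $P'$ has square zero. The $\beta$-exceptional divisor $\beta^*P'-\alpha^*D$ then has square zero, so it vanishes. In particular, $K_{S'}\cdot P'=K_S\cdot D=0$.

Replace $S'$ by the surface of Lemma~\ref{lem:minimal}, on which $\partial$ is still regular. For $t\gg0$, both $K_S+tD$ and $K_{S'}+tP'$ are nef. So $K_W-\alpha^*K_S$ and $K_W-\beta^*K_{S'}$ both equal the negative part of $K_W+t\alpha^*D$. Hence $\alpha$ and $\beta$ contract the same curves, and $S'\cong S$. Thus $\partial$ is regular on $S$, and the Kodaira--Spencer class of $S$ vanishes. Since $\delta a=0$ and $\delta s\neq0$, this contradicts Theorem~\ref{thm:sakai}(3).
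\end{proof}

\section{Abundance}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~{\upshape\ref{thm:main}}]
Let $f\colon X'\to Y$ be the Iitaka fibration of $K_\cF$ on a resolution $X'$ of $X$, and let $\cF'$ be the induced foliation. Let $\kk$ be the algebraic closure of $\C(Y)$, and let $S$ be the geometric generic fibre. We have $\kappa(K_{\cF'}|_S)=0$. Since $\cF$ is not abundant, \eqref{eq:easy} gives $\nu(K_{\cF'}|_S)>0$. This is impossible if $\dim S\leq1$. So $S$ is a surface, and
\begin{equation}\label{eq:fibre}
\kappa(K_{\cF'}|_S)=0,\qquad\nu(K_{\cF'}|_S)=1.
\end{equation}
In particular, $\kappa(\cF)=n-2$ and $\nu(\cF)=n-1$. As $\cF$ has canonical singularities, \eqref{eq:fibre} holds on every higher resolution. We may therefore blow up any Galois invariant finite subset of $S$.

Suppose that $\cF'$ is tangent to the fibres of $f$. It then induces a foliation on $S$ with canonical divisor $K_{\cF'}|_S$, and we may assume that its singularities are reduced. By McQuillan's theorem \cite{McQ08,Bru15}, a reduced foliation on a surface with $\kappa=0$ has $\nu=0$. This contradicts \eqref{eq:fibre}.

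Hence $\cF$ is generated by a derivation $\partial$ with $\partial y=1$ for some $y\in\C(Y)$. For any $y'\in\C(Y)$, the restriction of $dy'$ to $\cF'$ is a regular section of $K_{\cF'}$ on the generic fibre. By \eqref{eq:fibre}, it is proportional over $\C(Y)$ to the section given by $dy$. So $\partial y'\in\C(Y)$. Thus $\partial$ induces a derivation $\delta$ of $\kk$, and $(S,\partial)$ is a differential surface.

If $v$ is a local generator of $\cF'$, then $\partial=v/v(y)$. Therefore the divisor of the section $dy$ on $S$ is the polar divisor:
\begin{equation}\label{eq:KPi}
K_{\cF'}|_S\sim\Pi .
\end{equation}
After further blow-ups, $\Supp\Pi$ has simple normal crossings. We conclude by Theorem~\ref{thm:surface}(3). In both cases $S$ is ruled, so $X$ is uniruled.
\end{proof}

\begin{proof}[Proof of Theorem~{\upshape\ref{thm:threefold}}]
One direction is Theorem~\ref{thm:main}. Conversely, assume that $\kappa(\cF)\geq1$ and that $\cF$ is of Painlev\'e type or of Picard type over a smooth projective curve $Y$.

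By \cite{MP13}, there is a model with simple singularities which has a morphism to $Y$. We run a $K_\cF$-MMP over $Y$ \cite[Proposition 5.1]{Li25}; see also \cite{CS20}. We obtain a $\Q$-factorial projective model $f\colon X_1\to Y$ on which the foliation $\cF_1$ has canonical singularities and $K_{\cF_1}$ is nef over $Y$. Let $F$ be a general fibre. By the cone theorem \cite[Theorem 1.2]{Li25}, each $K_{\cF_1}$-negative extremal ray contains a curve of degree at least $-2$. Such a curve is not contained in a fibre, so $K_{\cF_1}+2F$ is nef.

Formula \eqref{eq:KPi} holds on every normal model fibred over $Y$. Apply it to a resolution whose geometric generic fibre dominates the surface of \S\ref{sub:types}. On this fibre, a section of $mK_\cF$ is a function which is regular on $U$, or on $E^\natural$, and hence constant. So the ratio of any two sections of $mK_{\cF_1}$ lies in $\C(Y)$. It follows that $\kappa(\cF)=1$, and that $mK_{\cF_1}-F$ is linearly equivalent to an effective divisor for some $m>0$.

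By \eqref{eq:KPi} and Proposition~\ref{prop:noregular}, $K_{\cF_1}|_F$ is linearly equivalent to a non-zero effective divisor. For an ample divisor $H$ we thus have
\[
(K_{\cF_1}+3F)^2\cdot H=(K_{\cF_1}+2F)^2\cdot H+2K_{\cF_1}\cdot F\cdot H>0.
\]
Therefore $\nu(\cF)\geq\nu(K_{\cF_1}+3F)\geq2$. Equality holds because $K_\cF$ is not big.
\end{proof}

\subsection{Examples}

\begin{example}\label{ex:exist}
Take any Painlev\'e equation, or equation \eqref{eq:picard}, and let $s$ be a non-constant function on a curve $Y$ of genus at least two. Let $f\colon X\to Y$ be a model on which the resulting foliation has canonical singularities. The map $f^*\Omega_Y^1\to\cO_X(K_\cF)$ is non-zero, so $\kappa(\cF)\geq1$. By Theorem~\ref{thm:threefold}, we have $\kappa(\cF)=1$ and $\nu(\cF)=2$.
\end{example}

\begin{example}\label{ex:theta}
Let $\sigma$ and $\zeta$ be the Weierstrass functions of a lattice $\Lambda$, and put $E=\C/\Lambda$. Lift the translations by $\Lambda$ to $\C_z\times\PP^1_w\times\PP^1_u$ so that $w+\zeta(z)$ and $u/\sigma(z)$ are invariant. The quotient $X$ is a $\PP^1$-bundle over the surface $\PP(V)\supset E^\natural$ of \S\ref{sub:types}.

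The vector field $\frac{\partial}{\partial z}-wu\frac{\partial}{\partial u}$ descends to $X$. It has no zero divisor, and it has a simple pole along $\{w=\infty\}$. With $\varepsilon=1/w$, the foliation is generated there by $\varepsilon\frac{\partial}{\partial z}-u\frac{\partial}{\partial u}$. At each singular point the linear part is neither nilpotent nor diagonalizable, so the singularities are canonical \cite[\S III.i]{MP13}. The divisor $K_\cF$ is the pullback of the boundary of $E^\natural$. Hence $\kappa(\cF)=0$ and $\nu(\cF)=1$.
\end{example}

\begin{thebibliography}{STT02}

\bibitem[Art70]{Art70} M. Artin, \emph{Algebraization of formal moduli II. Existence of modifications}, Ann. of Math. 91 (1970).

\bibitem[Bru15]{Bru15} M. Brunella, \emph{Birational geometry of foliations}, IMPA Monographs 1, Springer, 2015.

\bibitem[Bui86]{Bui86} A. Buium, \emph{Differential function fields and moduli of algebraic varieties}, Lecture Notes in Math. 1226, Springer, 1986.

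\bibitem[CS20]{CS20} P. Cascini and C. Spicer, \emph{On the MMP for rank one foliations on threefolds}, arXiv preprint, 2020.

\bibitem[CS26]{CS26} P. Cascini and C. Spicer, \emph{Recent progress on the Minimal Model Program for foliations}, arXiv:2604.09027.

\bibitem[GR12]{GR12} A. Guillot and J. Rebelo, \emph{Semicomplete meromorphic vector fields on complex surfaces}, J. Reine Angew. Math. 667 (2012).

\bibitem[KM98]{KM98} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[Li25]{Li25} M. Li, \emph{MMP for generalized foliated threefolds of rank one}, arXiv preprint, 2025.

\bibitem[Man98]{Man98} Yu. I. Manin, \emph{Sixth Painlev\'e equation, universal elliptic curve, and mirror of $\PP^2$}, Amer. Math. Soc. Transl. Ser. 2, 186 (1998).

\bibitem[Mat86]{Mat86} H. Matsumura, \emph{Commutative ring theory}, Cambridge University Press, 1986.

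\bibitem[McQ08]{McQ08} M. McQuillan, \emph{Canonical models of foliations}, Pure Appl. Math. Q. 4 (2008).

\bibitem[MM74]{MM74} B. Mazur and W. Messing, \emph{Universal extensions and one dimensional crystalline cohomology}, Lecture Notes in Math. 370, Springer, 1974.

\bibitem[MP13]{MP13} M. McQuillan and D. Panazzolo, \emph{Almost \'etale resolution of foliations}, J. Differential Geom. 95 (2013).

\bibitem[Nak04]{Nak04} N. Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs 14, 2004.

\bibitem[Oka79]{Oka79} K. Okamoto, \emph{Sur les feuilletages associ\'es aux \'equations du second ordre \`a points critiques fixes de P. Painlev\'e}, Japan. J. Math. 5 (1979).

\bibitem[Sak01]{Sak01} H. Sakai, \emph{Rational surfaces associated with affine root systems and geometry of the Painlev\'e equations}, Comm. Math. Phys. 220 (2001).

\bibitem[Sei66]{Sei66} A. Seidenberg, \emph{Derivations and integral closure}, Pacific J. Math. 16 (1966).

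\bibitem[STT02]{STT02} M.-H. Saito, T. Takebe and H. Terajima, \emph{Deformation of Okamoto--Painlev\'e pairs and Painlev\'e equations}, J. Algebraic Geom. 11 (2002).

\end{thebibliography}

\end{document}
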